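\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On Pitman's Theorem for Non-Colliding Brownian Motions on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
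\maketitle

\begin{abstract}
\noindent Let $B$ be a Brownian motion in the zero-sum hyperplane of $\R^m$, and apply to it, cyclically and indefinitely, the $m$ Pitman transforms attached to the walls of the affine Weyl chamber of type $A$. Using maximal functionals and an invariance principle for random words, we show that the queue lengths produced by these transforms converge almost surely. After time inversion, their limits are the spacings of $m$ Brownian motions on the circle conditioned never to collide. The eigenvalues of a Brownian motion on the unitary group are thereby represented as an explicit functional of $m$ real Brownian motions. This extends to every $m$ a theorem proved for $m=2$ by Bougerol and Defosseux. We also show that, away from time zero, only finitely many of the transforms affect the increments of the path, and we find the conditional law of $B(t)$ given the limit up to time $t$.
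\end{abstract}

\section{Introduction}

A real Brownian motion, less twice its running minimum, is a Brownian motion conditioned to stay positive. This theorem of Pitman \cite{Pit} is the first of a family of identities between Brownian functionals and spectra of random matrices. Baryshnikov \cite{Ba} and Gravner, Tracy and Widom \cite{GTW} identified a maximal functional of $m$ Brownian motions with the top eigenvalue of the Gaussian unitary ensemble (GUE). O'Connell and Yor \cite{OY} and Bougerol and Jeulin \cite{BJ} then represented the whole eigenvalue process of a Hermitian Brownian motion. Biane, Bougerol and O'Connell \cite{BBO} showed that, for every finite Coxeter group, a finite composition of one-dimensional Pitman transforms turns Brownian motion into Brownian motion conditioned to stay in the Weyl chamber.

One route to such identities goes through random words. The Robinson--Schensted--Knuth shape of a word is written as a maximal functional of its letter counts, and an invariance principle carries the formula over to Brownian motion (see also O'Connell \cite{OC}). Houdr\'e and Litherland \cite{HL} developed this method for Markov words. In their work the combinatorial step holds path by path, and so the Brownian motions may be dependent. The resulting functionals need not be top eigenvalues of Gaussian Hermitian matrices of the same size, as Houdr\'e and Kidonakis \cite{HK} have recently shown.

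We are concerned here with a different question: is there a Pitman theorem for \emph{unitary} matrices? The eigenvalues of a unitary Brownian motion are Brownian motions on the circle conditioned never to collide (Dyson \cite{Dy}, Hobson and Werner \cite{HW}). Their state space is an alcove, whose reflection group is infinite and has no longest element, so the construction of \cite{BBO} does not apply. Frenkel \cite{Fr} related the heat kernel of a compact group to the characters of its affine Lie algebra. Lecouvey, Lesigne and Peign\'e \cite{LLP} proved a discrete Pitman theorem for random walks attached to Kac--Moody algebras, and Defosseux \cite{De} obtained space-time Brownian motions conditioned to stay in an affine Weyl chamber as limits of highest weight chains.

These results do not give a representation in terms of the Brownian path, because the number of transforms needed by the discrete walk is unbounded in the scaling limit. Bougerol and Defosseux \cite{BD} solved the problem for $m=2$, where the alcove is an interval, and found that the two limits really do not commute. The iterated Pitman transforms of Brownian motion fail to converge, but convergence is restored when the last of them is replaced by a L\'evy transform. Their proof rests on dihedral groups and on an explicit description of the string coordinates by independent exponential variables, both special to $m=2$. A converse, also for $m=2$, is due to Defosseux and Herent \cite{DH}. To our knowledge, the problem has remained open for every $m\ge3$.

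We solve it for all $m$. Following the method of \cite{HL}, we first establish pathwise estimates, one of which comes from the maximal functional of periodically repeated, and hence dependent, lines. We then pass to the limit in a model of random words, which is the model of \cite{LLP,De,DH}. The new step is the control of the infinitely many transforms that an invariance principle cannot see. In the multisegment coordinates of Leclerc, Thibon and Vasserot \cite{LTV}, we show that the iterated transforms forget any finite modification of the data. By Kolmogorov's zero-one law, the asymptotic error is then a constant which does not depend on time. Looking at small times shows that this constant is zero.

Section 2 contains the deterministic estimates. In Section 3 we state the representation theorem, and prove it at the end of that section. Section 4 gives the conditional law of the Brownian motion and removes the restriction on its drift. Section 5 restates the results for unitary matrices, and Section 6 lists some questions that we leave open.

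\section{Combinatorics}

Fix $m\ge2$, and let $\hh=\{x\in\R^m:x_1+\dots+x_m=0\}$, with the Euclidean scalar product. The standard basis vectors $e_i$ are indexed modulo $m$, and $\equiv$ denotes congruence modulo $m$. For $i\in\Z$, $t\ge0$ and $x\in\hh$, set
\[
\alpha_i=e_i-e_{i+1},\qquad a_i(t,x)=\ip{\alpha_i}{x}+t\one_{i\equiv0}.
\]
For every $m\ge2$,
\begin{equation}\label{cartan}
\sum_{i=1}^m a_i(t,x)=t,\qquad
\ip{\alpha_j}{\alpha_k}=2\cdot\one_{k\equiv j}-\one_{k\equiv j+1}-\one_{k\equiv j-1}.
\end{equation}
The \emph{alcove} is the simplex $\A=\{x\in\hh:x_1\ge\dots\ge x_m\ge x_1-1\}$. Thus $x\in t\A$ if and only if all the $a_i(t,x)$ are non-negative. These numbers are then the spacings of $x_1,\dots,x_m$ on a circle of length $t$.

A \emph{path} is a continuous map $f:[0,\infty)\to\hh$ with $f(0)=0$. Its $i$th Pitman transform is
\[
P_if(t)=f(t)-\Big(\min_{0\le s\le t}a_i(s,f(s))\Big)\alpha_i.
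\]
We apply these transforms cyclically, setting $f^{(0)}=f$ and $f^{(k)}=P_kf^{(k-1)}$. For $k\ge1$, let
\begin{equation}\label{defy}
\xi_k(t)=-\min_{0\le s\le t}a_k\big(s,f^{(k-1)}(s)\big),\qquad
y_k(t)=a_k\big(t,f^{(k-1)}(t)\big)+\xi_k(t).
\end{equation}
Then $f^{(k)}=f^{(k-1)}+\xi_k\alpha_k$. In queueing language, $y_k\ge0$ is the length of the $k$th queue, and the non-decreasing function $\xi_k$ is its unused service. Their restrictions to $[0,t]$ depend continuously, in the uniform norm, on the restriction of $f$ to $[0,t]$.

\begin{proposition}\label{pathbounds}
For every path and every $t\ge0$,
\begin{itemize}
\item[(i)] $0\le y_k(t)\le t+\xi_m(t)$ for all $k\ge1$;
\item[(ii)] $\xi_k(t)=o(k)$ as $k\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) For $p\ge0$, \eqref{cartan} gives
\[
D_p(t):=\sum_{k=p+1}^{p+m}y_k(t)-t
=\sum_{k=p+1}^{p+m}\xi_k(t)+\sum_{p<j<k\le p+m}\ip{\alpha_j}{\alpha_k}\xi_j(t)
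=\xi_{p+m}(t)-\xi_{p+1}(t).
\]
Let $p\ge1$, and let $s\le t$ attain the minimum which defines $\xi_{p+m}(t)$. Then $\xi_{p+m}(s)=\xi_{p+m}(t)$ and $y_{p+m}(s)=0$. Since $\xi_{p+1}$ is non-decreasing,
\[
D_p(t)\le D_p(s)=D_{p-1}(s)-y_p(s)\le D_{p-1}(s).
\]
By induction, $D_p(t)\le\max_{s\le t}D_0(s)\le\xi_m(t)$. As $y_k(t)\le t+D_{k-1}(t)$, (i) follows.

(ii) Extend the coordinates of $f$ to lines $F_j$, $j\in\Z$, by $F_j=f_j$ for $1\le j\le m$ and $F_{j+m}(s)=F_j(s)-s$. Then $F_j(s)-F_{j+1}(s)=a_j(s,f(s))$ for all $j$. For integers $b\le c$, consider the maximal functional
\[
G_f(b,c)=\max_{0=t_{c+1}\le t_c\le\dots\le t_b=t}\ \sum_{j=b}^c\big(F_j(t_j)-F_j(t_{j+1})\big).
\]
We claim that
\begin{equation}\label{lpp}
G_{P_if}(b,c)\le G_f(b,c+1).
\end{equation}
Since $G$ is non-decreasing in $c$, it is enough to show that $G_{P_if}(b,c)\le G_f(b,c)$ when $c\not\equiv i$.

For $j\equiv i$, let $g=F_{j+1}-F_j$, and let $\xi$ be the running maximum of $g$. The transform $P_i$ replaces each such pair $(F_j,F_{j+1})$ by $(F_j+\xi,F_{j+1}-\xi)$. The lines $b,\dots,c$ consist of complete pairs, of unchanged lines, and possibly of the line $b\equiv i+1$, whose increments decrease. For a complete pair, fix $t_{j+2}=u$ and $t_j=v$, and maximize over $t_{j+1}$. The pair contributes $F_j(v)-F_{j+1}(u)$ plus
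\[
\max_{[u,v]}g\quad\text{before the transform},\qquad
\xi(u)+\xi(v)+\max_{[u,v]}(g-2\xi)\quad\text{after it}.
\]
These agree if $\xi(u)=\xi(v)$. Otherwise the first equals $\xi(v)$, and the second is at most $\xi(v)$, because $g-2\xi\le-\xi(u)$ on $[u,v]$. This proves \eqref{lpp}. (The two-line computation is a well-known one; see \cite{BBO,DOV}.)

Iterating \eqref{lpp}, we get, for $1\le b\le m$,
\[
f^{(k)}_b(t)=G_{f^{(k)}}(b,b)\le G_f(b,b+k)\le
V_k:=\max_{0=s_0\le\dots\le s_{k+1}=t}\ \sum_{r=0}^k|f(s_{r+1})-f(s_r)|.
\]
At most $t/\epsilon$ of the intervals $[s_r,s_{r+1}]$ are longer than $\epsilon$, so $V_k=o(k)$ by uniform continuity. The coordinates of $f^{(k)}(t)$ sum to zero, and therefore $|f^{(k)}(t)|=o(k)$. Since $\xi_k\alpha_k=f^{(k)}-f^{(k-1)}$, (ii) follows.
\end{proof}

\begin{Rem}
The first $m-1$ transforms do not involve the wall $a_0=0$, and a telescoping sum gives
\[
y_1(t)+\dots+y_{m-1}(t)=f_1(t)-\min_{0=t_0\le\dots\le t_m=t}\ \sum_{i=1}^m\big(f_i(t_i)-f_i(t_{i-1})\big).
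\]
The minimum is the functional which describes the bottom row of the limiting Young diagram in \cite{HL}.
\end{Rem}

We next introduce a second system of queues, which acts on arrays. Its relation to the first will be explained in Section 3. Let $n=(n_{l,i})$ be a non-negative array, with rows $l\ge1$ and columns $i\in\Z/m\Z$. Call it \emph{admissible} if $n_{l,i}\to0$ as $l\to\infty$ and if the series
\begin{equation}\label{defT}
T_{l,i}=\sum_{r\ge l}(n_{r,i-1}-n_{r,i}),\qquad
\omega(n)=\sum_{l\ge1}\Big(\sum_{i=1}^m n_{l,i}\,(e_{i-l+1}-e_{i+1})\Big)
\end{equation}
converge, not necessarily absolutely. Given a column $i$, set
\[
U_l=\sup_{r\ge l}(-T_{r,i}),\qquad u_l=U_l-U_{l+1}.
\]
Then $U_l$ decreases to $0$. Also $0\le u_l\le n_{l,i}$, since $-T_{l,i}\le U_{l+1}+n_{l,i}$. Define the non-negative array $\mathcal E_in$ by the replacements
\[
n_{l,i}\mapsto n_{l,i}-u_l,\qquad n_{l,i-1}\mapsto n_{l,i-1}+u_{l+1},\qquad l\ge1.
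\]
It is again admissible, and the tail sums change according to
\begin{equation}\label{updateT}
T_{l,j}\mapsto T_{l,j}+U_l\,(\one_{j\equiv i}-\one_{j\equiv i+1})+U_{l+1}\,(\one_{j\equiv i}-\one_{j\equiv i-1}).
\end{equation}

Let $n^{0}=n$ and $n^{k}=\mathcal E_kn^{k-1}$. Write $T^k$ for the tail sums of $n^k$, and $U^k,u^k$ for the quantities used at the $k$th step. Finally, let
\begin{equation}\label{defsigma}
\xi_k(n)=U^k_1,\qquad
\sigma_k(n)=\Big\langle\alpha_k,\ \omega(n)-\sum_{j<k}\xi_j(n)\alpha_j\Big\rangle-\xi_k(n).
\end{equation}
By \eqref{updateT}, each of these is a positively homogeneous Lipschitz function of $(T,\omega)$, where $T$ is given the supremum norm. In particular, they do not change when a constant is added to a row of $n$.

The following loss of memory is the main deterministic ingredient of the paper.

\begin{theorem}\label{memory}
Let $n$ and $\tilde n$ be admissible arrays which differ in finitely many rows, and assume that $\xi_k(n)=o(k)$ and $\xi_k(\tilde n)=o(k)$. Then, as $k\to\infty$,
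\[
\xi_k(n)-\xi_k(\tilde n)\to0\qquad\text{and}\qquad\sigma_k(n)-\sigma_k(\tilde n)\to0.
\]
\end{theorem}

\begin{proof}
We first work with $n$ alone, and show that its queues become empty. Let $Q^k_l=T^{k-1}_{l,k}+U^k_l\ge0$. Since $\sum_iT^p_{l,i}=0$, \eqref{updateT} gives, for $p\ge0$,
\begin{equation}\label{window}
\Delta^p_l:=\sum_{k=p+1}^{p+m}Q^k_l
=\sum_{k=p+1}^{p+m}U^k_l-\sum_{k=p+1}^{p+m-1}U^k_l-U^{p+1}_{l+1}
=U^{p+m}_l-U^{p+1}_{l+1}.
\end{equation}
We claim that
\begin{equation}\label{empty}
\lim_{p\to\infty}\ \sup_{l\ge1}\Delta^p_l=0.
\end{equation}

Let $p\ge1$. If $U^{p+m}_l=0$, then $\Delta^p_l=0$. Otherwise the supremum which defines $U^{p+m}_l$ is attained at some $r\ge l$, and there $U^{p+m}_r=U^{p+m}_l$ and $Q^{p+m}_r=0$. As $U^{p+1}_{r+1}\le U^{p+1}_{l+1}$,
\[
\Delta^p_l\le\Delta^p_r=\Delta^{p-1}_r-Q^p_r\le\Delta^{p-1}_r.
\]
Thus, for each $L\ge1$,
\begin{equation}\label{maxprinciple}
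\sup_{l\ge L}\Delta^p_l\ \text{ is non-increasing in $p$, and is at most }U^m_L.
\end{equation}

Now fix $l$, let $K\ge l$, and let $\Phi_r=\sum_{k\le K}u^k_r$ be the mass which leaves row $r$ during the first $K$ steps. Write $|n_r|=\sum_in_{r,i}$. Then $0\le|n^K_r|=|n_r|-\Phi_r+\Phi_{r+1}$, and so $\Phi_l\le\Phi_r+\sum_{j<r}|n_j|$ for all $r\ge l$. Moreover, $\sum_r\Phi_r=\sum_{k\le K}\xi_k(n)$. Averaging over $K<r\le2K$, we obtain
\[
\Phi_l\le\frac1K\sum_{k\le K}\xi_k(n)+\sum_{j\le2K}|n_j|=o(K).
\]
Hence, by \eqref{window},
\[
\sum_{p=0}^{K-1}\Delta^p_l\le\Phi_l+\sum_{k=K+1}^{K+m-1}\xi_k(n)=o(K).
\]
It follows that $\liminf_p\sum_{l<L}\Delta^p_l=0$ for every $L$. By \eqref{maxprinciple}, the limit in \eqref{empty} exists and is at most $U^m_L$. Letting $L\to\infty$ proves \eqref{empty}. The same conclusion holds for $\tilde n$, whose associated quantities we mark with a tilde.

Suppose that the two arrays agree in all rows $l>L$. The update of a row uses only that row and those of larger index, so $n^k$ and $\tilde n^k$ agree in these rows for all $k$. In particular, $U^k_l=\tilde U^k_l$ for $l>L$. By \eqref{window}, \eqref{empty} and a downward induction on $l$,
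\[
U^k_l-\tilde U^k_l\to0\qquad\text{for every }l\ge1.
\]
The case $l=1$ is the first assertion.

Since $Q^k_l$ and $\tilde Q^k_l$ tend to $0$, we also have $T^{k-1}_{l,k}-\tilde T^{k-1}_{l,k}\to0$. Each column is used once in any $m$ consecutive steps, and by \eqref{updateT} the one-step changes of $T^k_{l,i}-\tilde T^k_{l,i}$ tend to $0$. Therefore $T^k_{l,i}-\tilde T^k_{l,i}\to0$ for all $l$ and $i$. The signed array $d^k=n^k-\tilde n^k$ is supported in the first $L$ rows, and it thus satisfies $d^k_{l,i-1}-d^k_{l,i}\to0$. Constant rows do not contribute to $\omega$, and so $\omega(d^k)\to0$.

Moving a unit of mass from $(l,i)$ to $(l-1,i-1)$, or deleting it when $l=1$, changes $\omega$ by $-\alpha_i$. Hence $\omega(d^k)=\omega(d^{k-1})-(\xi_k(n)-\xi_k(\tilde n))\alpha_k$. By \eqref{defsigma},
\[
\sigma_k(n)-\sigma_k(\tilde n)=\ip{\alpha_k}{\omega(d^{k-1})}-\big(\xi_k(n)-\xi_k(\tilde n)\big)\to0.\qedhere
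\]
\end{proof}

\section{The Limiting Shape in the Alcove}

We begin by recalling the classical description of the process to be represented; see \cite{Dy,HW,Bi}. Let $p_s$ be the transition density of standard Brownian motion in $\hh$, and let $\Gamma=\hh\cap\Z^m$. By the reflection principle, the motion killed on the boundary of $\A$ has transition density
\begin{equation}\label{reflection}
p^{\A}_s(x,z)=\sum_{u\in S_m}\sum_{\beta\in\Gamma}\sgn(u)\,p_s(x,uz+\beta).
\end{equation}
Its ground state $\varphi$ is a multiple of $\prod_{i<j}\sin\pi(x_i-x_j)$. We normalize it so that $\nu(dx)=\varphi(x)^2dx$ is a probability measure on $\A$, and we call $c_0$ the ground state energy. \emph{Brownian motion in the alcove} is the diffusion $Z$ whose transition density with respect to $\nu$ is the symmetric kernel
\begin{equation}\label{defq}
q_s(x,z)=\frac{e^{c_0s}\,p^{\A}_s(x,z)}{\varphi(x)\varphi(z)}=\sum_\chi e^{-c_\chi s}\chi(x)\overline{\chi(z)}.
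\end{equation}
Here $\chi$ runs over the irreducible characters of $SU(m)$, evaluated at $\diag(e^{2\pi{\rm i}x_1},\dots,e^{2\pi{\rm i}x_m})$, and $c_\chi$ grows quadratically with the highest weight of $\chi$. The characters are orthonormal in $L^2(\nu)$ and span a dense subspace of $C(\A)$.

The alcove parametrizes the conjugacy classes of $SU(m)$, and $Z$ is the conjugacy class of a Brownian motion on that group. Accordingly, $q$ is continuous and strictly positive on $(0,\infty)\times\A\times\A$, and $q_s\to1$ uniformly as $s\to\infty$. Started in the interior $\A^\circ$, the process $Z$ never reaches the boundary.

Here is our main result. Its proof occupies the rest of the section, and the restriction on the drift is removed in Theorem~\ref{alldrifts}.

\begin{theorem}\label{main}
Let $m\ge2$, and let $B$ be a standard Brownian motion in $\hh$, started at $0$, with drift $\gamma\in\A^\circ$. Let $B^{(k)}=P_k\cdots P_1B$, and let $y_k$ be the queue lengths \eqref{defy}. There is a continuous process $R$, with $R(t)\in t\A$, having the following properties.
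\begin{itemize}
\item[(i)] Almost surely, for $1\le i\le m$,
\[
\lim_{p\to\infty}\ \sup_{t\ge0}\big|y_{pm+i}(t)-a_i(t,R(t))\big|=0.
\]
\item[(ii)] The process $(sR(1/s))_{s>0}$ is a Brownian motion in the alcove started at $\gamma$.
\item[(iii)] Almost surely, for every $s>0$ there is a finite $K$ such that
\[
B^{(k)}(t)-B^{(k)}(s)=R(t)-R(s)\qquad\text{for all }k\ge K\text{ and }t\ge s.
\]
\end{itemize}
\end{theorem}

Let $\varpi_1,\dots,\varpi_{m-1}$ be the basis of $\hh$ dual to $\alpha_1,\dots,\alpha_{m-1}$. Parts (i) and (iii) give two formulas for $R(t)$ in terms of the Brownian path up to time $t$.

\begin{corollary}\label{formulas}
Almost surely, for all $t>0$,
\[
R(t)=\lim_{p\to\infty}\sum_{i=1}^{m-1}y_{pm+i}(t)\,\varpi_i
=\lim_{s\downarrow0}\ \lim_{k\to\infty}\big(B^{(k)}(t)-B^{(k)}(s)\big).
\]
\end{corollary}

\begin{Example}\label{two}
The queue length $y_k$ is the $k$th spacing of the L\'evy transform $B^{(k-1)}+\frac12\xi_k\alpha_k$. When $m=2$, one spacing determines the point, and so (i) says that these L\'evy transforms converge to $R$. Up to normalization, this is the theorem of Bougerol and Defosseux \cite{BD}. They also show that $\xi_k(t)$ then tends to a positive constant, so that $B^{(k)}(t)$ itself has no limit. For larger $m$, each of the $m$ spacings is read from its own L\'evy transform.
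\end{Example}

From now on, $\gamma\in\A^\circ$ is fixed. We first apply Theorem~\ref{memory} to a random array. Let $\theta_i=a_i(1,\gamma)>0$, so that $\theta_1+\dots+\theta_m=1$, and let $r_{l,i}=\theta_i+\theta_{i-1}+\dots+\theta_{i-l+1}$. Given independent exponential variables $\zeta_{l,i}$ of mean one, define
\[
\mathbf n_{l,i}=\zeta_{l,i}/r_{l,i},\qquad \mathbf n[N]_{l,i}=\lfloor N\mathbf n_{l,i}\rfloor,\quad N\ge1.
\]
For an admissible array $n$, write $S(n)=(\xi_k(n),\sigma_k(n))_{k\ge1}$. Sequence spaces carry the product topology.

\begin{proposition}\label{zeroone}
The array $\mathbf n$ is almost surely admissible, and $S(\mathbf n[N])/N\to S(\mathbf n)$ in probability. Moreover, there is a constant $\kappa\in[0,\infty]$ such that, almost surely on the event $\{\xi_k(\mathbf n)=o(k)\}$,
\[
\limsup_{k\to\infty}|\sigma_k(\mathbf n)|=\kappa.
\]
\end{proposition}

\begin{proof}
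We have $r_{l,i}\ge l\min_j\theta_j$ and $|r_{l,i}-r_{l,i'}|\le1$. By the Borel--Cantelli lemma, $\mathbf n_{l,i}\to0$, and each $\mathbf n[N]$ has finite support. With $r=r_{l,i}$, the variable $\mathbf n[N]_{l,i}/N$ has mean $1/(N(e^{r/N}-1))$. Its variance and the absolute value of the derivative of this mean in $r$ are both equal to $(2N\sinh(r/2N))^{-2}\le r^{-2}$. So the difference of two entries in row $l$ of $\mathbf n[N]/N$ has mean and variance $O(l^{-2})$, uniformly in $N$. The same is true for $\mathbf n$.

Each coordinate of the series \eqref{defT} is a sum of such differences, one from each row. By Kolmogorov's maximal inequality, these series converge almost surely, and the supremum of their tails beyond row $L$ tends to $0$ in probability as $L\to\infty$, uniformly in $N$. Since $\mathbf n[N]/N\to\mathbf n$ entrywise, $(T,\omega)$ converges in probability in the supremum norm. This proves the first assertion.

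Fix $x\in\R$. Among the admissible arrays with $\xi_k=o(k)$, let $H_1$ be the set where $\limsup_k|\sigma_k|\le x$, and let $H_2$ be the set where $\limsup_k|\sigma_k|>x$. Let $\tilde{\mathbf n}$ be obtained from $\mathbf n$ by resampling its first $L$ rows, and let $\mathcal T_L$ be the $\sigma$-field generated by the other rows. By Theorem~\ref{memory},
\[
0=\PP(\mathbf n\in H_1,\ \tilde{\mathbf n}\in H_2)
=\E\big[\PP(\mathbf n\in H_1\mid\mathcal T_L)\,\PP(\mathbf n\in H_2\mid\mathcal T_L)\big].
\]
By backward martingale convergence and the zero-one law, the right-hand side tends to $\PP(\mathbf n\in H_1)\PP(\mathbf n\in H_2)$ as $L\to\infty$. For every $x$, one of these two probabilities is therefore zero, and the second assertion follows.
\end{proof}

The link between paths and arrays comes from the affine Lie algebra $\widehat{\mathfrak{sl}}_m$. Its real weight space is $\R\Lambda\oplus\hh\oplus\R\delta$, where $\Lambda$ is the basic fundamental weight. The weight $t\Lambda+x+c\delta$ has \emph{level} $t$ and \emph{finite part} $x$, and the $i$th simple coroot takes the value $a_i(t,x)$ on it. The simple roots are $\hat\alpha_i=\alpha_i+\one_{i\equiv0}\delta$, and the Weyl vector is $\rho=m\Lambda+\bar\rho$, with $\bar\rho=\varpi_1+\dots+\varpi_{m-1}$. Let $\B(\lambda)$ and $\B(\infty)$ be Kashiwara's crystals. Write $\tilde e_i$ for the raising operators, and $\varepsilon_i(b)$ for the number of times $\tilde e_i$ can be applied to $b$. We use the following published results.

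\medskip\noindent\textbf{(F1) Paths} (Littelmann \cite{Li}; for the identification with Kashiwara's crystals, \cite{Jo,Ka2}).
The crystal $\B(\Lambda)$ is realized by the piecewise linear paths on $[0,1]$ generated from $s\mapsto s\Lambda$ by the root operators. They have level $s$ at time $s$, and the weight of a path is its endpoint. The concatenations of $j$ such paths form the crystal $\B(\Lambda)^{\otimes j}$. Each of its connected components is isomorphic to $\B(\lambda)$, for a dominant integral weight $\lambda$ of level $j$, whose finite part $\bar\lambda$ thus lies in $j\A$. If a concatenation has finite part $f$, then $\varepsilon_i=-\min_{s\le j}a_i(s,f(s))$, and $\tilde e_i^{\,\varepsilon_i}$ replaces $f$ by $P_if$ (see also \cite{BBO}).

\medskip\noindent\textbf{(F2) Arrays} (Kashiwara \cite{Ka1}; Leclerc, Thibon and Vasserot \cite{LTV}).
There is an injection $\B(\lambda)\to\B(\infty)$ which commutes with every $\tilde e_i$, preserves every $\varepsilon_i$, and subtracts $\lambda$ from weights. The crystal $\B(\infty)$ is realized by the finitely supported arrays of non-negative integers having a zero in every row. (These are the aperiodic multisegments, $n_{l,i}$ being the multiplicity of the segment of length $l$ ending at $i$.) In this realization,
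\[
\wt(n)=-\sum_{l,i}n_{l,i}(\hat\alpha_i+\hat\alpha_{i-1}+\dots+\hat\alpha_{i-l+1}),\qquad
\varepsilon_i(n)=\max_{l\ge1}(-T_{l,i}).
\]
If $\varepsilon_i(n)>0$ and $l$ is the largest maximizer, then $\tilde e_i$ moves one unit from $(l,i)$ to $(l-1,i-1)$, deleting it if $l=1$.

\medskip\noindent\textbf{(F3) Characters} (Kac \cite[Chapters 6 and 10]{Kac}).
The Weyl group consists of the maps
\[
w:\ t\Lambda+x+c\delta\ \mapsto\ t\Lambda+(ux+t\beta)+\big(c-\ip{ux}{\beta}-t|\beta|^2/2\big)\delta,
\qquad u\in S_m,\ \beta\in\Gamma,
\]
with $\sgn(w)=\sgn(u)$, and it preserves the weight multiplicities of $\B(\lambda)$. For a linear form $h$ which is positive on the simple roots, let $J(\mu)=\sum_w\sgn(w)e^{h(w\mu)}$. Then
\[
\sum_{b\in\B(\lambda)}e^{h(\wt b)}=\frac{J(\lambda+\rho)}{J(\rho)},\qquad
\sum_{b\in\B(\infty)}e^{h(\wt b)}=\frac{e^{h(\rho)}}{J(\rho)}.
\]

\medskip
In (F2), an application of $\tilde e_i$ in row $l$ raises $T_{l,i}$ by $1$, raises $T_{r,i}$ by $2$ for $r<l$, and leaves $T_{r,i}$ unchanged for $r>l$. Successive applications therefore take place in rows of non-decreasing index. The one which lowers $\varepsilon_i$ from $v$ to $v-1$ takes place in the last row where the original $-T_{l,i}$ is at least $v$. Exactly $u_l$ of them occur in row $l$, and so $\tilde e_i^{\,\varepsilon_i}n=\mathcal E_in$.

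Now take a concatenation of $j$ paths, with finite part $f$, in a component isomorphic to $\B(\lambda)$, and let $n$ be its image in $\B(\infty)$. The finite part of $\wt(n)$ is $-\omega(n)$, so $f(j)=\bar\lambda-\omega(n)$. By (F1), (F2), \eqref{defy} and \eqref{defsigma},
\begin{equation}\label{dictionary}
\xi_k(j)=\xi_k(n),\qquad a_k(j,\bar\lambda)-y_k(j)=\sigma_k(n),\qquad k\ge1.
\end{equation}

We can now define the random words. For $N\ge1$, let
\[
h_\gamma(t\Lambda+x+c\delta)=\frac{\ip{\gamma}{x}+c}{N},\qquad
\ch_\lambda(\gamma)=\sum_{b\in\B(\lambda)}e^{h_\gamma(\wt b)}.
\]
Note that $h_\gamma(\hat\alpha_i)=\theta_i/N$. Draw independent letters from the alphabet $\B(\Lambda)$, the letter $b$ having probability $e^{h_\gamma(\wt b)}/\ch_\Lambda(\gamma)$. Let $f$ be the finite part of their concatenation. Let $\mathcal F_j$ be the $\sigma$-field generated by the connected component of the first $j$ letters, and let $\lambda_j$ be the highest weight of this component, which plays the role of the shape of the word. By the tensor product rule, the component of a word determines that of each prefix, so $(\mathcal F_j)$ is a filtration. Set
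\[
B_N(t)=f(Nt)/N,\qquad X_N(t)=\bar\lambda_{\lfloor Nt\rfloor}/N\in t\A.
\]
This rescaling commutes with the transforms $P_i$.

Let us evaluate the characters. If $\mu=\ell(\Lambda+z)+c\delta$ and $s=N/\ell$, then, for $w$ as in (F3),
\[
h_\gamma(w\mu)=\frac cN+\frac{|\gamma|^2+|z|^2-|uz+\beta-\gamma|^2}{2s}.
\]
For $\lambda$ dominant of level $j$, take $s=N/(j+m)$ and $z=(\bar\lambda+\bar\rho)/(j+m)$. Then \eqref{reflection}, \eqref{defq} and (F3) give the following formulas, which go back to \cite{Fr}:
\begin{align}
\psi_N(\lambda):=e^{-h_\gamma(\lambda+\rho)}J(\lambda+\rho)&=\frac{p^{\A}_s(\gamma,z)}{p_s(\gamma,z)},\label{psi}\\
\ch_\lambda(\gamma)&=C_{\lambda,N}\,e^{j|\gamma|^2/2N}\,\frac{q_s(\gamma,z)}{q_{N/m}(\gamma,\bar\rho/m)}.\label{char}
\end{align}
Here $C_{\lambda,N}$ does not depend on $\gamma$.

\begin{proposition}\label{invariance}
Along a subsequence, $\big(B_N,(X_N(t))_{t\in\mathbb Q,\,t>0}\big)$ converges in law to a pair $(B,X)$, the first component for the topology of locally uniform convergence. Here $B$ is a Brownian motion with drift $\gamma$, and $X$ has the finite-dimensional distributions of $tZ(1/t)$, where $Z$ is a Brownian motion in the alcove started at $\gamma$.
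\end{proposition}

\begin{proof}
The weights of $\B(\Lambda)$ have the form $\Lambda+\beta-d\delta$ with $\beta\in\Gamma$. By Weyl invariance, their multiplicities depend only on $d-|\beta|^2/2$. So the finite part $\beta$ of the weight of a random letter has probability proportional to $e^{-|\beta-\gamma|^2/2N}$. By Poisson summation, $\sum_{\beta\in\Gamma}e^{-|\beta-x|^2/2N}$ is independent of $x\in\hh$ up to a factor $1+O(e^{-cN})$, where $c>0$. Hence, uniformly in $v\in\hh$,
\begin{equation}\label{theta}
\ch_\Lambda(\gamma)=C_Ne^{|\gamma|^2/2N}\big(1+O(e^{-cN})\big),\qquad
\E e^{\ip{v}{\beta}}=e^{\ip{v}{\gamma}+N|v|^2/2}\big(1+O(e^{-cN})\big),
\end{equation}
with $C_N$ independent of $\gamma$. All the moments of $\beta/\sqrt N$ therefore converge to those of a standard Gaussian vector. Jensen's inequality, applied to all $v$ of norm $N^{-2}$, gives $\E\beta\to\gamma$. By Donsker's theorem for triangular arrays, $f(\lfloor Nt\rfloor)/N$ converges to a Brownian motion with drift $\gamma$.

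We next bound the motion inside a letter. By (F1) and \eqref{cartan}, all the $a_i$ are bounded in absolute value along the letter by $1+\sum_i\varepsilon_i$. Condition on the $i$-string which contains the letter, and let $\ell+1$ be the number of its elements. On this string, $\varepsilon_i$ takes the values $0,\dots,\ell$ with decreasing probabilities, and $a_i(1,\beta)=\ell-2\varepsilon_i$. Thus $a_i(1,\beta)\ge\ell/2$ with conditional probability at least $1/4$. For every $\epsilon>0$, the fourth moment of $\beta$ now gives
\[
\PP(\varepsilon_i\ge\epsilon N)\le\PP(\ell\ge\epsilon N)\le4\,\PP\big(a_i(1,\beta)\ge\epsilon N/2\big)=O(N^{-2}).
\]
A union bound over $O(N)$ letters shows that $B_N\Rightarrow B$. Since $X_N(t)$ lies in the compact set $t\A$, a joint subsequential limit $(B,X)$ exists.

To identify $X$, let $\gamma'\in\A^\circ$. The likelihood ratio of the first $j$ letters, for the parameter $\gamma'$ against $\gamma$, and its conditional expectation given $\mathcal F_j$ are
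\begin{equation}\label{likelihood}
L_j=e^{\ip{\gamma'-\gamma}{f(j)}/N}\Big(\frac{\ch_\Lambda(\gamma)}{\ch_\Lambda(\gamma')}\Big)^j,\qquad
M_j=\frac{\ch_{\lambda_j}(\gamma')}{\ch_{\lambda_j}(\gamma)}\Big(\frac{\ch_\Lambda(\gamma)}{\ch_\Lambda(\gamma')}\Big)^j.
\end{equation}
Thus $(M_j)$ is an $(\mathcal F_j)$-martingale of mean one. For fixed $t>0$, \eqref{char}, \eqref{theta} and the continuity and positivity of $q$ give
\begin{equation}\label{Mlimit}
M_{\lfloor Nt\rfloor}=\frac{q_{1/t}(\gamma',X_N(t)/t)}{q_{1/t}(\gamma,X_N(t)/t)}+o(1),
\end{equation}
uniformly over all words. The ratio is a bounded continuous function of $X_N(t)$, so the martingale identities pass to the limit. With $Y(t)=X(t)/t$, the process $q_{1/t}(\gamma',Y(t))/q_{1/t}(\gamma,Y(t))$, indexed by the positive rationals, is a martingale of mean one for the filtration $(\mathcal G_t)$ of $X$.

Multiply by $\chi(\gamma')$ and integrate with respect to $\nu(d\gamma')$. We find that $e^{-c_\chi/t}\chi(Y(t))/q_{1/t}(\gamma,Y(t))$ is a martingale of mean $\int\chi\,d\nu$. This mean is zero unless $\chi$ is trivial, in which case $c_\chi=0$. Hence, for $r<t$ and $g=\chi$,
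\[
\E\frac{g(Y(t))}{q_{1/t}(\gamma,Y(t))}=\int g\,d\nu,\qquad
\E\Big[\frac{g(Y(t))}{q_{1/t}(\gamma,Y(t))}\,\Big|\,\mathcal G_r\Big]
=\frac{\int g(z)\,q_{1/r-1/t}(z,Y(r))\,\nu(dz)}{q_{1/r}(\gamma,Y(r))}.
\]
By density, these identities hold for all $g\in C(\A)$. So $Y(t)$ has law $q_{1/t}(\gamma,z)\nu(dz)$, and its conditional law given $\mathcal G_r$ is
\[
\frac{q_{1/t}(\gamma,z)\,q_{1/r-1/t}(z,Y(r))}{q_{1/r}(\gamma,Y(r))}\,\nu(dz).
\]
These are the marginals and the transition kernels of $t\mapsto Z(1/t)$.
\end{proof}

It remains to show that $X$ is a function of $B$, and that this function is the one announced.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(B,X)$ be as in Proposition~\ref{invariance}. We extend $X$ by continuity to a process on $[0,\infty)$ with the law of $tZ(1/t)$, and $X(0)=0$. It is enough to prove (i) and (iii) with $R=X$. Indeed, (i) then exhibits $X$ as a measurable function of $B$, so that all three statements hold for any Brownian motion with drift $\gamma$. With $\xi_k$ and $y_k$ computed from $B$, let
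\[
\sigma_k(t)=a_k(t,X(t))-y_k(t),\qquad S(t)=(\xi_k(t),\sigma_k(t))_{k\ge1}.
\]
Since $0\le a_k(t,X(t))\le t$, Proposition~\ref{pathbounds}(i) gives
\begin{equation}\label{small}
|\sigma_k(t)|\le t+\xi_m(t),\qquad k\ge1,\ t\ge0.
\end{equation}

\emph{Step 1: for rational $t>0$, the law of $S(t)$ is absolutely continuous with respect to that of $S(\mathbf n)$.}
Let $\mu_N$ be the probability measure on $\B(\infty)$ proportional to
\[
e^{h_\gamma(\wt n)}=\exp\Big(-\frac1N\sum_{l,i}r_{l,i}\,n_{l,i}\Big).
\]
The law of $\mathbf n[N]$ is given by the same expression on all finitely supported arrays of non-negative integers. Such an array is, in a unique way, the sum of an element of $\B(\infty)$ and an array with constant rows, and its weight factorizes accordingly. Subtracting from each row of $\mathbf n[N]$ its minimum thus produces an array of law $\mu_N$, and this operation does not change $S$.

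Let $j=\lfloor Nt\rfloor$, let $n$ be the image in $\B(\infty)$ of the first $j$ letters, and put $S_N=S(n)/N$. By \eqref{dictionary} and the continuous mapping theorem, $(S_N,X_N(t))\Rightarrow(S(t),X(t))$ along our subsequence. Given $\mathcal F_j$, the law of $n$ is $\mu_N$ conditioned on the image of $\B(\lambda_j)$. By (F3), this image has $\mu_N$-measure $\psi_N(\lambda_j)$.

Let $g:\hh\to[0,1]$ be continuous, with compact support in $t\A^\circ$. By \eqref{psi}, there is $c_g>0$ such that, for $N$ large, $\psi_N(\lambda_j)\ge c_g$ whenever $g(X_N(t))>0$. For every bounded continuous $F\ge0$, we then have
\[
\E\big[F(S_N)\,g(X_N(t))\big]\le c_g^{-1}\,\E F\big(S(\mathbf n[N])/N\big).
\]
By Proposition~\ref{zeroone}, we obtain in the limit $\E[F(S(t))g(X(t))]\le c_g^{-1}\E F(S(\mathbf n))$. This inequality between measures extends to all Borel $F\ge0$. Since $X(t)\in t\A^\circ$ almost surely, Step 1 follows.

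\emph{Step 2: almost surely, $\sigma_k(t)\to0$ for every rational $t>0$.}
By Proposition~\ref{pathbounds}(ii), $\xi_k(t)=o(k)$. So Step 1 and Proposition~\ref{zeroone} show that, almost surely,
\[
\limsup_{k\to\infty}|\sigma_k(t)|=\kappa\qquad\text{for every rational }t>0.
\]
The constant $\kappa$ does not depend on $t$. By \eqref{small}, $\kappa\le t+\xi_m(t)$, and letting $t\downarrow0$ gives $\kappa=0$.

\emph{Step 3: stabilization.}
Fix a rational $s>0$. Since $Z$ is continuous and stays in $\A^\circ$ on $[0,1/s]$,
\[
\eta:=\inf_{t\ge s}\ \min_i a_i(t,X(t))>0\qquad\text{almost surely}.
\]
Choose $K$ such that $|\sigma_k(s)|<\eta/2$ for all $k>K$. For $t\ge s$, let
\[
\tilde X(t)=X(s)+B^{(K)}(t)-B^{(K)}(s),\qquad
\tau=\inf\{t\ge s:\min_ia_i(t,\tilde X(t))\le\eta/2\}>s.
\]
We show by induction on $k>K$ that $\xi_k$ is constant on $[s,\tau)$. Indeed, if $B^{(k-1)}-B^{(K)}$ is constant on this interval, then for $s\le t<\tau$,
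\[
a_k\big(t,B^{(k-1)}(t)\big)+\xi_k(s)=y_k(s)+a_k(t,\tilde X(t))-a_k(s,X(s))=a_k(t,\tilde X(t))-\sigma_k(s)>0.
\]
Thus no new minimum is reached, $\xi_k(t)=\xi_k(s)$, and
\begin{equation}\label{frozen}
y_k(t)=a_k(t,\tilde X(t))-\sigma_k(s),\qquad s\le t<\tau.
\end{equation}
Let $k\to\infty$ in \eqref{frozen}, along each residue class. By Step 2, $\tilde X=X$ at the rational points of $[s,\tau)$, and so on all of $[s,\tau)$. If $\tau$ were finite, continuity would give $\min_ia_i(\tau,X(\tau))\le\eta/2$, which is impossible. Hence $\tau=\infty$. This proves (iii) for rational $s$, and therefore for all $s>0$.

Finally, \eqref{frozen} now reads $\sigma_k(t)=\sigma_k(s)$ for all $t\ge s$ and $k>K$. Together with \eqref{small}, this yields
\[
\limsup_{k\to\infty}\ \sup_{t\ge0}|\sigma_k(t)|\le s+\xi_m(s).
\]
Letting $s\downarrow0$ proves (i).
\end{proof}

\section{Fine Structure of the Limiting Functional}

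In Pitman's theorem, the position of the Brownian motion given the transformed path is uniform on an interval, with an exponential tilt when there is a drift \cite{RP}. Here is the corresponding statement on the circle. The series \eqref{defq} converges locally uniformly for complex $x$, uniformly in $z\in\A$. It thus defines $q_s(x,z)$ as an analytic function of $x\in\hh$.

\begin{theorem}\label{conditional}
In the setting of Theorem~\ref{main}, for all $t>0$ and $v\in\hh$,
\begin{equation}\label{DH}
\E\big[e^{\ip{v}{B(t)}}\,\big|\,R(r),\ r\le t\big]
=e^{t\ip{v}{\gamma}+t|v|^2/2}\ \frac{q_{1/t}(\gamma+v,R(t)/t)}{q_{1/t}(\gamma,R(t)/t)}.
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $t$ is rational and that $\gamma'=\gamma+v\in\A^\circ$. Let $j=\lfloor Nt\rfloor$, and let $H$ be a bounded continuous function of the values of a path at finitely many rational times in $(0,t]$. By \eqref{likelihood}, $\E[L_jH(X_N)]=\E[M_jH(X_N)]$. By \eqref{theta}, the variables $L_j$ are bounded in $L^2$, and
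\[
L_j=(1+o(1))\exp\big(\ip{v}{B_N(j/N)}-t\ip{v}{\gamma}-t|v|^2/2\big).
\]
We pass to the limit, using \eqref{Mlimit} and the equality $X=R$. This shows that the two sides of \eqref{DH} have the same integral against $H(R)$. Both integrals are analytic in $v$ and continuous in $t$, so the identity extends to all $v$ and $t$. A monotone class argument completes the proof.
\end{proof}

Formula \eqref{DH} reveals a symmetry under the affine Weyl group. For $\gamma\in\hh$, let $[\gamma]$ be the unique point of $\A$ of the form $u\gamma+\beta$, with $u\in S_m$ and $\beta\in\Gamma$.

\begin{theorem}\label{alldrifts}
Let $B$ have an arbitrary drift $\gamma\in\hh$. Then parts (i) and (iii) of Theorem~\ref{main} hold with $t$ restricted to any bounded interval, and Corollary~\ref{formulas} holds. The process $(sR(1/s))_{s>0}$ is a Brownian motion in the alcove started at $[\gamma]$. In particular, the law of $R$ depends on $\gamma$ only through $[\gamma]$.
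\end{theorem}

\begin{proof}
Fix $\gamma_0\in\A^\circ$ and $t_0>0$, and let $v=\gamma-\gamma_0$. On $[0,t_0]$, the law of $B$ with drift $\gamma$ has density $\exp(\ip{v}{B(t_0)}-t_0\ip{v}{\gamma_0}-t_0|v|^2/2)$ with respect to its law with drift $\gamma_0$. The pathwise assertions on $[0,t_0]$ involve only the restriction of $B$ to that interval, and so they remain true. By Theorem~\ref{conditional}, the change of drift multiplies the law of $(R(t))_{t\le t_0}$ by
\[
\frac{q_{1/t_0}(\gamma,R(t_0)/t_0)}{q_{1/t_0}(\gamma_0,R(t_0)/t_0)}.
\]
Since $\chi(\gamma)=\chi([\gamma])$ for every character, we may replace $\gamma$ by $[\gamma]$ in this ratio. By the Markov property at time $1/t_0$, it is then the density of $(Z(s))_{s\ge1/t_0}$ started at $[\gamma]$, with respect to the same process started at $\gamma_0$. As $t_0$ is arbitrary, the theorem follows.
\end{proof}

\section{Connections to Random Unitary Matrices}

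Give $U(m)$ the bi-invariant metric defined by the scalar product $-\operatorname{tr}(XY)/4\pi^2$ on its Lie algebra, and let Brownian motion have half the Laplacian as its generator. Let $W$ be a standard Brownian motion in $\R^m$, started at $0$, with drift $x\in\R^m$. Write $W=B+\overline W(1,\dots,1)$, where $\overline W$ is the average of the coordinates. Let $R$ be the functional of $B$ given by Corollary~\ref{formulas}, and set $\mathbf R_j=R_j+\overline W$.

\begin{theorem}\label{unitary}
The process
\[
\big\{\exp\big(2\pi{\rm i}\,s\,\mathbf R_j(1/s)\big):1\le j\le m\big\},\qquad s>0,
\]
has the law of the spectrum of a Brownian motion on $U(m)$ started at $\diag(e^{2\pi{\rm i}x_1},\dots,e^{2\pi{\rm i}x_m})$.
\end{theorem}

\begin{proof}
Write $x=\gamma+\bar x(1,\dots,1)$ with $\gamma\in\hh$. The Brownian motion on $U(m)$ is the product of two independent factors. One is a Brownian motion on $SU(m)$ started at $\diag(e^{2\pi{\rm i}\gamma_j})$. The other is $e^{2\pi{\rm i}b(s)}$, where $b$ is a real Brownian motion of variance $1/m$ started at $\bar x$. By Theorem~\ref{alldrifts}, the conjugacy class of the first factor has the law of $sR(1/s)$. By time inversion, $b$ has the law of $s\overline W(1/s)$. Finally, $\overline W$ is independent of $B$.
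\end{proof}

\begin{Rem}
For $x=0$, the functional $\mathbf R(t)$ interpolates between two classical ensembles. As $t\to0$, the matrix at time $1/t$ converges in law to a Haar unitary matrix, so the points $e^{2\pi{\rm i}\mathbf R_j(t)/t}$ converge in law to the circular unitary ensemble. As $t\to\infty$, the logarithm of the $SU(m)$ factor is asymptotically Gaussian, so $R(t)/\sqrt t$ converges in law to the spectrum of the traceless GUE. Up to scale, the latter is the limiting shape for uniform iid words \cite{HL}.
\end{Rem}

\section{Concluding Remarks}

We have obtained a Pitman theorem for every alcove of type $A$. We close with three questions which the proof does not answer.

\medskip\noindent\textbullet\quad Theorem~\ref{memory} applies to $\xi_k$ as well as to $\sigma_k$. The argument of Step 2 therefore shows that $\limsup_k\xi_k(t)$ and $\liminf_k\xi_k(t)$ are deterministic and independent of $t>0$. For $m=2$ they coincide, and their value is found in \cite{BD}. Our representation does not need these constants, and we have not determined them for $m\ge3$.

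\medskip\noindent\textbullet\quad The zero-one law gives no rate of convergence. The tails of the series \eqref{defT} suggest that the error $\sigma_k(t)$ has order $k^{-1/2}$. It would be interesting to prove this, and to estimate the number $K$ in Theorem~\ref{main}(iii) as $s\to0$.

\medskip\noindent\textbullet\quad The path model and the character formula are available for every affine Lie algebra. The arrays with independent rows, and the identity \eqref{window} for the cyclic order of the transforms, are particular to type $A$. Alcoves of other types, and other orders, are not treated here.

\begin{thebibliography}{99}

\bibitem{Ba} Yu.~Baryshnikov, GUEs and queues, \emph{Probab. Theory Related Fields} 119 (2001), 256--274.

\bibitem{Bi} P.~Biane, Matrix valued Brownian motion and a paper by P\'olya, \emph{S\'eminaire de Probabilit\'es XLII}, Lecture Notes in Math. 1979, Springer, 2009, 171--185.

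\bibitem{BBO} P.~Biane, P.~Bougerol and N.~O'Connell, Littelmann paths and Brownian paths, \emph{Duke Math. J.} 130 (2005), 127--167.

\bibitem{BD} P.~Bougerol and M.~Defosseux, Pitman transforms and Brownian motion in the interval viewed as an affine alcove, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{BJ} P.~Bougerol and T.~Jeulin, Paths in Weyl chambers and random matrices, \emph{Probab. Theory Related Fields} 124 (2002), 517--543.

\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022), 201--285.

\bibitem{De} M.~Defosseux, Affine Lie algebras and conditioned space-time Brownian motions in affine Weyl chambers, \emph{Probab. Theory Related Fields} 165 (2016), 649--665.

\bibitem{DH} M.~Defosseux and C.~Herent, A converse to Pitman's theorem for a space-time Brownian motion in a type $A_1^1$ Weyl chamber, \emph{Electron. J. Probab.} 29 (2024).

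\bibitem{Dy} F.~J.~Dyson, A Brownian-motion model for the eigenvalues of a random matrix, \emph{J. Math. Phys.} 3 (1962), 1191--1198.

\bibitem{Fr} I.~B.~Frenkel, Orbital theory for affine Lie algebras, \emph{Invent. Math.} 77 (1984), 301--352.

\bibitem{GTW} J.~Gravner, C.~A.~Tracy and H.~Widom, Limit theorems for height fluctuations in a class of discrete space and time growth models, \emph{J. Stat. Phys.} 102 (2001), 1085--1132.

\bibitem{HW} D.~G.~Hobson and W.~Werner, Non-colliding Brownian motions on the circle, \emph{Bull. London Math. Soc.} 28 (1996), 643--650.

\bibitem{HK} C.~Houdr\'e and D.~Kidonakis, Markovian random words, a Gaussian random matrix model and beyond, arXiv:2610.12950.

\bibitem{HL} C.~Houdr\'e and T.~J.~Litherland, On the limiting shape of Young diagrams associated with Markov random words, arXiv:1110.4570.

\bibitem{Jo} A.~Joseph, \emph{Quantum Groups and Their Primitive Ideals}, Springer, 1995.

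\bibitem{Kac} V.~G.~Kac, \emph{Infinite-Dimensional Lie Algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{Ka1} M.~Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, \emph{Duke Math. J.} 63 (1991), 465--516.

\bibitem{Ka2} M.~Kashiwara, Similarity of crystal bases, \emph{Contemp. Math.} 194 (1996), 177--186.

\bibitem{LTV} B.~Leclerc, J.-Y.~Thibon and E.~Vasserot, Zelevinsky's involution at roots of unity, \emph{J. Reine Angew. Math.} 513 (1999), 33--51.

\bibitem{LLP} C.~Lecouvey, E.~Lesigne and M.~Peign\'e, Conditioned random walks from Kac--Moody root systems, \emph{Trans. Amer. Math. Soc.} 368 (2016), 3177--3210.

\bibitem{Li} P.~Littelmann, Paths and root operators in representation theory, \emph{Ann. of Math.} 142 (1995), 499--525.

\bibitem{OC} N.~O'Connell, A path-transformation for random walks and the Robinson--Schensted correspondence, \emph{Trans. Amer. Math. Soc.} 355 (2003), 3669--3697.

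\bibitem{OY} N.~O'Connell and M.~Yor, A representation for non-colliding random walks, \emph{Electron. Commun. Probab.} 7 (2002), 1--12.

\bibitem{Pit} J.~W.~Pitman, One-dimensional Brownian motion and the three-dimensional Bessel process, \emph{Adv. in Appl. Probab.} 7 (1975), 511--526.

\bibitem{RP} L.~C.~G.~Rogers and J.~W.~Pitman, Markov functions, \emph{Ann. Probab.} 9 (1981), 573--582.

\end{thebibliography}

\end{document}
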